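\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{enumerate}

\numberwithin{equation}{section}

\newtheoremstyle{theoremstyle}{10pt}{5pt}{\itshape}{}{\bfseries}{:}{.5em}{}
\newtheoremstyle{examplestyle}{10pt}{5pt}{}{}{\bfseries}{:}{.5em}{}

\theoremstyle{theoremstyle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{examplestyle}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\unit}{\mathbf{1}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\G}{\mathbf{G}_{\mathfrak{m}}}
\newcommand{\MGL}{\mathbf{MGL}}
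\newcommand{\KGL}{\mathbf{KGL}}
\newcommand{\KQ}{\mathbf{KQ}}
\newcommand{\KW}{\mathbf{KW}}
\newcommand{\kq}{\mathbf{kq}}
\newcommand{\MZ}{\mathbf{M}\mathbb{Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\minus}{\smallsetminus}

\title{{\bf On smooth models for motivic spectra}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
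We determine the stable motivic homotopy types of smooth varieties over a field of characteristic zero, up to $\PP^1$-suspension.
A finite motivic spectrum is of this form if and only if its motivic cohomology vanishes universally in the bidegrees $(p,q)$ with $p>2q$, and then the variety can be chosen affine.
As a consequence there are topologically contractible smooth complex affine varieties with nontrivial algebraic and hermitian $K$-theory.
This answers the generalized Serre question in the negative.
We also show that the motivic sphere $S^{p,q}$ has the unstable homotopy type of a smooth scheme exactly when $q<p\leq 2q$ or $p=q\leq 1$.
\end{abstract}

\section{Introduction}
\label{section:introduction}
Every finite complex is homotopy equivalent to an open manifold, so every finite spectrum in topology is a desuspension of a manifold.
In the stable motivic homotopy category $\SH$ of a field, the relation between spectra and smooth varieties is less direct.
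Smooth varieties generate the category of very effective motivic spectra under homotopy colimits and extensions \cite{so}.
Ananyevskiy, R\"ondigs and {\O}stv{\ae}r \cite{aro} showed that the resulting cover $\kq$ of hermitian $K$-theory $\KQ$ has the Betti realization and the motivic cohomology that one expects from topology.
They also pointed out that little is known about the geometric content of such covers.
Behind this lies a basic question.
Which of the spectra that are built from smooth varieties are again smooth varieties?

Call $\E\in\SH$ \emph{smoothable} if $\Sigma^{2a,a}\E$ is the suspension spectrum of a pointed smooth affine variety for some $a\geq 0$.
There are two evident necessary conditions.
\begin{itemize}
\item The spectrum $\E$ is \emph{finite}, i.e., it lies in the smallest triangulated subcategory containing $\Sigma^{p,q}Y_+$ for all smooth $Y$ and all integers $p,q$.
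\item Since higher Chow groups vanish in negative degrees, every smooth projective variety $P$ satisfies
\begin{equation}
\label{equation:vanishing}
H^{p,q}(\E\wedge P_+;\Z)=0 \quad\text{for } p>2q.
\end{equation}
\end{itemize}
Our main result, Theorem \ref{thm:main}, says that in characteristic zero these conditions are also sufficient.
In particular, smoothable spectra are closed under extensions and under fibers of arbitrary stable maps.
Every finite cell spectrum with cells $S^{p,q}$ in the range $p\leq 2q$ is smoothable, whatever its attaching maps are, and every finite motivic spectrum is a bigraded desuspension of a single smooth affine variety.

The closest earlier work concerns particular homotopy types.
Asok, Doran and Fasel \cite{adf} studied the split affine quadrics as models for the spheres $S^{2q-1,q}$ and $S^{2q,q}$, and they used \eqref{equation:vanishing} to exclude smooth models for $S^{p,q}$ when $p>2q$.
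Their results do not cover the range $p<2q-1$.
Asok, Dubouloz and {\O}stv{\ae}r \cite{ado} took up the general question and constructed smooth models for $\PP^1$-suspensions of smooth affine schemes.

Section \ref{sec:modifications} deals with the affine modifications of Kaliman and Zaidenberg \cite{kz}, whose motivic homotopy theory was studied in \cite{dpo}.
A variant in higher codimension realizes the stable fiber of any morphism of smooth affine schemes.
It also settles the case of spheres, unstably and over any field.
By Theorem \ref{thm:spheres}, for $q<p\leq 2q$ the sphere $S^{p,q}$ is an explicit smooth hypersurface in $\A^{p+1}$, and the only other spheres with a smooth model are $S^0$ and $\G$.
The first new example is the cubic fourfold
\begin{equation}
\label{equation:cubic}
S^{4,3}\simeq\{sv=x_1x_2x_3+x_2x_3-x_1x_3-x_2\}\subset\A^5.
\end{equation}

In Section \ref{sec:rectifying} we express stable maps in terms of morphisms of smooth affine schemes, when the target is the dual of a suitable smooth projective variety or a simplicial desuspension of such a dual.
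The main input is the affine representability theorem for quadrics of Asok, Hoyois and Wendt \cite{ahw}.
Section \ref{sec:smoothing} completes the proof of Theorem \ref{thm:main} by means of algebraic cobordism and Bondarko's weight structures \cite{bondarko}.

Section \ref{sec:computations} gives an application to Betti realization.
The generalized Serre question asks whether every algebraic vector bundle on a topologically contractible smooth complex affine variety is trivial.
It has even been conjectured that such varieties are stably $\A^1$-contractible.
We refer to the survey \cite{ao} for both problems, to \cite{asok} and \cite{hko} for positive results in dimensions two and three, and to \cite{ad} for nontrivial bundles on contractible varieties that are not affine.
Theorem \ref{thm:serre} gives a negative answer to both problems.
For every finite abelian group $A$ it provides a smooth complex affine variety $X$ such that $X(\CC)$ is contractible, while the Grothendieck group, the total Chow group and the Witt group are
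\begin{equation}
\label{equation:serre}
K_0(X)\cong\Z\oplus A,\qquad CH^{*}(X)\cong\Z\oplus A,\qquad W(X)\cong\Z/2\oplus A/2.
\end{equation}
Our proof gives no explicit bound on the dimension of $X$, or on the integer $a$ in Theorem \ref{thm:main}.

The following notation is used in all sections.
\vspace{0.05in}

\noindent
\begin{tabular}{l|l}
$F$ & base field, of characteristic zero from Section \ref{sec:rectifying} on\\
$\SH(Y)$, $\SH$ & motivic spectra over $Y$ and over $F$\\
$\unit$, $S^{p,q}$, $T^a$ & sphere spectrum, $S^{p-q}\wedge\G^{\wedge q}$, and $S^{2a,a}$\\
$Y_+$, $\widetilde{Y}$ & suspension spectrum of a smooth $Y$, fiber of $Y_+\to\unit$\\
$Y^*$, $Y_\sharp$, $Y_*$, $Y_!$ & functors attached to $Y\to\Spec(F)$\\
$\cT_Y$, $\Sigma^\xi$ & tangent bundle, Thom twist by a virtual bundle $\xi$\\
$P^\vee=P_*\unit$ & dual of $P_+$ for a smooth projective $P$\\
$\MZ$, $\MGL$ & motivic cohomology, algebraic cobordism\\
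$\KGL$, $\KW$ & algebraic $K$-theory, Witt theory
\end{tabular}
\vspace{0.05in}

Schemes are separated and of finite type over $F$, and varieties are integral.
A rational point of $Y$ identifies $\widetilde{Y}$ with the suspension spectrum of the pointed scheme $Y$.
We freely use homotopy purity \cite{mv} and the six operations \cite{ayoub}, \cite{hoyois.six}.
An \emph{extension} of $\E''$ by $\E'$ is the middle term of a cofiber sequence $\E'\to\E\to\E''$.

\section{Modifications and spheres}
\label{sec:modifications}
We say that a closed subscheme $X$ of a smooth affine scheme $Y$ is \emph{cut out transversally} by $w_1,\dotsc,w_r$ if these functions generate the ideal of $X$ and $w\colon Y\to\A^r$ is smooth along $X$.

\begin{definition}
\label{def:modification}
Let $y_1,\dotsc,y_c,w_1,\dotsc,w_r$ be polynomials on $\A^N$, where $c\geq 1$.
Suppose that the $y_i$ cut out $Y\subset\A^N$ transversally and that the $w_j$ cut out $X\subset Y$ transversally.
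The associated \emph{modification} is
\[
M=\Bigl\{(x,v)\in\A^N\times\A^{cr}\ \Big\vert\ w_j(x)=\sum_{i=1}^c y_i(x)v_{ij}\ \text{ for } 1\leq j\leq r\Bigr\}.
\]
Let $M^\circ\subset M$ be the complement of the zero fiber of $y\colon M\to\A^c$.
\end{definition}

\begin{lemma}
\label{lem:modification}
The scheme $M$ is smooth, and $y$ cuts out $X\times\A^{cr}\subset M$ transversally.
The collapse map to $M/M^\circ\simeq T^c\wedge X_+$ and the inclusion $X\subset Y$ form a cofiber sequence in $\SH$
\begin{equation}
\label{equation:fiber}
\widetilde{M}\to T^c\wedge X_+\to T^c\wedge Y_+.
\end{equation}
If $X$ is an affine space and $M^\circ$ has a rational point, there is an equivalence of pointed motivic spaces $\Sigma^{1,0}M\simeq T^c\wedge Y$.
\end{lemma}
\begin{proof}
The projection $M^\circ\to\A^N\minus Y$ is a torsor under a vector bundle.
Hence it is smooth and a motivic equivalence.
The zero fiber of $y$ is $X\times\A^{cr}$.
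At its points the differentials $dy_i$ and $dw_j-\sum_i v_{ij}dy_i$ are linearly independent, which proves the first assertion.

Purity is natural for transversal maps.
So the projection $M\to\A^N$ induces a map between the cofiber sequences
\[
\widetilde{M^\circ}\to\widetilde{M}\to T^c\wedge X_+
\quad\text{and}\quad
\widetilde{\A^N\minus Y}\to 0\to T^c\wedge Y_+.
\]
It is an equivalence on the first terms, and \eqref{equation:fiber} follows.
Unstably, the same comparison identifies the connecting map $M/M^\circ\to\Sigma^{1,0}M^\circ$ with the map of pointed spaces $T^c\wedge X_+\to T^c\wedge Y_+$.
Taking cofibers gives $\Sigma^{1,0}M\simeq T^c\wedge(Y/X)$, and hence the last assertion.
\end{proof}

The choice of base points in the last assertion is immaterial, since the suspension of a pointed space agrees with its unreduced suspension.

Suppose that $X\subset\A^N$ is cut out transversally by $w_1,\dotsc,w_r$.
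The modification for $X\subset\A^N\times\{0\}\subset\A^N\times\A^c$ is the deformation space
\[
D_c(X)=\Bigl\{(x,s,v)\ \Big\vert\ w_j(x)=\sum_{i=1}^c s_iv_{ij}\ \text{ for } 1\leq j\leq r\Bigr\}.
\]
Its open subscheme $D_c(X)^\circ$ is dense and is an affine bundle over $\A^N\times(\A^c\minus 0)$.
Thus $D_c(X)$ is a smooth affine variety with a rational point, and \eqref{equation:fiber} reads
\begin{equation}
\label{equation:deformation}
\widetilde{D_c(X)}\simeq T^c\wedge\widetilde{X}.
\end{equation}
We recall the unstable form of this equivalence, which goes back to \cite{ado}.

\begin{lemma}
\label{lem:deformation}
If $X$ is pointed, then $D_c(X)\simeq T^c\wedge X$ as motivic spaces.
\end{lemma}
\begin{proof}
Put $D=D_c(X)$.
The base point $x$ gives a section $s\mapsto(x,s,0)$ of $D\to\A^c$, whose restriction $\A^c\minus 0\to D^\circ$ is an equivalence.
So the subsheaf $D^\circ\cup\A^c$ of $D$ is contractible.
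The quotient of $D$ by this subsheaf is the cofiber of $\A^c/(\A^c\minus 0)\to D/D^\circ$, which is $T^c\wedge X$ by purity.
\end{proof}

Define polynomials $f_j\in\Z[x_1,\dotsc,x_{j+1}]$ by
\[
f_0=x_1(1-x_1),\qquad f_1=x_2(1+x_1)-x_1,\qquad f_j=x_{j+1}f_{j-1}-x_j\quad (j\geq 2).
\]

\begin{theorem}
\label{thm:spheres}
Let $F$ be any field and $p\geq q\geq 0$.
The motivic space $S^{p,q}$ is equivalent to a smooth $F$-scheme if and only if $q<p\leq 2q$ or $p=q\leq 1$.
For $q<p\leq 2q$ it is equivalent to the smooth hypersurface
\begin{equation}
\label{equation:spheres}
\{s_1v_1+\dotsb+s_{p-q}v_{p-q}=f_{2q-p}(x)\}\subset\A^{p+1}.
\end{equation}
\end{theorem}
\begin{proof}
Let $H_j=\{f_j=0\}\subset\A^{j+1}$.
We claim that $f_j$ cuts out $H_j$ transversally and that $\Sigma^{1,0}H_j\simeq S^{j+1,j}$.
This is clear for $H_0=S^0$ and for $H_1=\{(1+x_1)(1-x_2)=1\}\cong\G$.
For $j\geq 2$ there is an equality of ideals $(f_{j-1},x_j)=(x_{j-1},x_j)$.
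Thus $x_j$ cuts out $\A^{j-2}\subset H_{j-1}$ transversally, and $H_j$ is the modification for $\A^{j-2}\subset H_{j-1}\subset\A^j$.
The scheme $H_j^\circ$ has a rational point with $x_{j-1}=1$ and $x_j=0$.
Lemma \ref{lem:modification} gives $\Sigma^{1,0}H_j\simeq\G\wedge\Sigma^{1,0}H_{j-1}$, and the claim follows by induction.
The hypersurface \eqref{equation:spheres} is $D_i(H_j)$ for $i=p-q\geq 1$ and $j=2q-p$.
By Lemma \ref{lem:deformation} it is equivalent to $T^i\wedge H_j\simeq S^{2i+j,i+j}=S^{p,q}$.

The spheres $S^{0,0}$ and $S^{1,1}$ are smooth schemes.
If $p>2q$, the nonzero group $H^{p,q}(S^{p,q};\Z)$ rules out a smooth model, as in \cite{adf}.

Finally, suppose that $X\simeq\G^{\wedge q}$ with $X$ smooth and $q\geq 2$.
A section of the sheaf $\G^{\wedge q}$ over a connected smooth scheme is either the base point or a $q$-tuple of units different from $1$; see \cite[\S3.2]{morel}.
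In particular, this sheaf of sets is $\A^1$-invariant.
The equivalence is therefore given by a section $X\to\G^{\wedge q}$, and this is an epimorphism of sheaves by \cite[\S2, Corollary 3.22]{mv}.
Comparing $H^{0,0}$ and $H^{1,1}$ shows that $X$ is connected and that $\cO(X)^\times=F^\times$.
So the section is constant, a contradiction.
\end{proof}

\begin{remark}
Over $\CC$ no affine model of $S^{p,q}$ has dimension less than $p$, since its singular homology is nonzero in degree $p$.
\end{remark}

Every morphism of smooth affine schemes can be brought into the form required by Definition \ref{def:modification}.
Call a smooth scheme \emph{parallelizable} if its tangent bundle is free of constant rank.

\begin{lemma}
\label{lem:intersection}
Every smooth affine scheme carries a vector bundle with parallelizable total space.
Every morphism $X\to Y$ of parallelizable smooth affine schemes lifts to a closed immersion $X\to Y\times\A^n$ whose image is cut out transversally.
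\end{lemma}
\begin{proof}
For the first assertion take a vector bundle $V$ such that $V\oplus\cT_X$ is free of constant rank.
For the second, choose any closed immersion $X\to Y\times\A^n=\Spec(R)$ over $Y$, with ideal $I$.
The conormal module $I/I^2$ is stably free, and it becomes free after increasing $n$.
Let $w_1,\dotsc,w_r\in I$ lift a basis.
The ideal $I/(w)$ of $R/(w)$ equals its square, so it is generated by an idempotent.
Lift this idempotent to $e\in I$.
Then $w_1,\dotsc,w_r$ and $(1-e)u-1$ cut out a copy of $X$ in $\Spec(R[u])$ transversally.
\end{proof}

Lemmas \ref{lem:deformation} and \ref{lem:intersection} show that if $\E$ is smoothable, then $T^a\wedge\E$ is the suspension spectrum of a pointed smooth affine variety for all large $a$.
Hence smoothability is invariant under smashing with $T^{\pm 1}$.

\begin{proposition}
\label{prop:morphisms}
Let $g_l\colon X\to Y_l$ for $1\leq l\leq m$ be morphisms of smooth affine schemes, and suppose that each $Y_l$ has a rational point.
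Then the fiber of $\widetilde{X}\to\bigoplus_l\widetilde{Y_l}$ is smoothable.
\end{proposition}
\begin{proof}
We use induction on $m$.
Replace $X$ and the $Y_l$ by parallelizable total spaces of vector bundles, and compose $g_l$ with the projection and the zero section.
Lemma \ref{lem:intersection} now applies to all schemes and morphisms at hand.
The case $m=0$ follows from \eqref{equation:deformation}.

For $m\geq 1$ choose closed immersions $X\subset Y_1\times\A^n\subset\A^N$ as in Definition \ref{def:modification}, where the first one lifts $g_1$.
Let $M$ be the modification.
By \eqref{equation:fiber} we have
\[
\widetilde{M}\simeq T^c\wedge\fib(\widetilde{X}\to\widetilde{Y_1}),
\]
compatibly with the maps to $T^c\wedge X_+$.

Fix $l\geq 2$, and let $Y_l\subset\A^{N'}$ be cut out transversally by polynomials $w'_j$.
Extend $g_l$ to a morphism $G\colon\A^N\to\A^{N'}$.
The functions $w'_j\circ G$ lie in the ideal $(y,w)$ of $X$.
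On $M$ this ideal is generated by $y$, so that $w'_j\circ G=\sum_i y_iv'_{ij}$ for some $v'_{ij}\in\cO(M)$.
We obtain a morphism
\[
g'_l=(G,y,v')\colon M\to D_c(Y_l)
\]
over $\A^c$, which covers $g_l$ on the zero fibers.
By naturality of purity, the two composites
\[
\widetilde{M}\xrightarrow{g'_l}\widetilde{D_c(Y_l)}\simeq T^c\wedge\widetilde{Y_l}
\quad\text{and}\quad
\widetilde{M}\to T^c\wedge\widetilde{X}\xrightarrow{g_l}T^c\wedge\widetilde{Y_l}
\]
agree after mapping to $T^c\wedge(Y_l)_+$.
The map $\widetilde{Y_l}\to(Y_l)_+$ is split injective because $Y_l$ has a rational point, so the two composites agree.
It follows that
\[
T^c\wedge\fib\Bigl(\widetilde{X}\to\bigoplus_{l\geq 1}\widetilde{Y_l}\Bigr)
\simeq
\fib\Bigl(\widetilde{M}\to\bigoplus_{l\geq 2}\widetilde{D_c(Y_l)}\Bigr).
\]
The right hand side is smoothable by induction.
\end{proof}

\section{Rectifying stable maps}
\label{sec:rectifying}
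From now on $F$ has characteristic zero.
Let $\cL$ be the additive category whose objects are finite formal sums of smooth affine schemes, and whose morphisms are matrices of integral linear combinations of morphisms of schemes.
The product of schemes makes it symmetric monoidal.
In the idempotent completion of $\cL$, let $\cB$ be the full subcategory of objects $B$ such that $B\oplus L_1\cong L_2$ for some $L_1,L_2\in\cL$.
If two of the objects $B$, $B'$, $B\oplus B'$ lie in $\cB$, then so does the third.
It follows that $\cB$ is closed under tensor products.

The assignment $X\mapsto X_+$ extends to an additive symmetric monoidal functor $B\mapsto|B|$ from $\cB$ to the homotopy category of motivic spectra.
For a pointed smooth affine scheme $X$ let $\overline{X}\in\cB$ be the summand complementary to the base point, so that $|\overline{X}|=\widetilde{X}$.
We shall use the quadrics
\[
Q_{2m}=\{t_1u_1+\dotsb+t_mu_m=z(1-z)\}\subset\A^{2m+1},
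\]
pointed at the origin.
They are equivalent to $T^m$ by \cite{adf} or Theorem \ref{thm:spheres}.
Put $\bT=\overline{Q_2}$ and $\bG=\overline{\G}$.
Powers of objects of $\cB$ are tensor powers.

\begin{definition}
\label{def:geometric}
Let $B,B'\in\cB$.
A map $\phi\colon|B|\to|B'|$ is a \emph{fraction} if $\phi=|\beta|\,|\sigma|^{-1}|\alpha|$ for a diagram
\[
B\xrightarrow{\alpha}C'\xleftarrow{\sigma}C\xrightarrow{\beta}B'
\]
in $\cB$ such that $|\sigma|$ is an equivalence.
It is \emph{geometric} if $\phi\wedge\id\colon|B\otimes\bT^a|\to|B'\otimes\bT^a|$ is a fraction for some $a\geq 0$.
\end{definition}

The proof of the next result uses the linearization by enlargement of matrices that is familiar from the localization of noncommutative rings \cite{cohn}.

\begin{proposition}
\label{prop:geometric}
Geometric maps are closed under sums, composition, inverses of equivalences, and smashing with $\id_{|B|}$ for $B\in\cB$.
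The fiber of a geometric map is smoothable.
\end{proposition}
\begin{proof}
It suffices to treat fractions.
Closure under smashing is clear, and sums are represented by block diagonal matrices.
Omitting the bars, composition is given by
\[
\beta_2\sigma_2^{-1}\alpha_2\beta_1\sigma_1^{-1}\alpha_1=
\begin{pmatrix}0&\beta_2\end{pmatrix}
\begin{pmatrix}\sigma_1&0\\-\alpha_2\beta_1&\sigma_2\end{pmatrix}^{-1}
\begin{pmatrix}\alpha_1\\0\end{pmatrix}.
\]
Row and column operations show that a fraction $\phi=\beta\sigma^{-1}\alpha$ has the same fiber as the realization of
\[
\mu=\begin{pmatrix}\alpha&-\sigma\\0&\beta\end{pmatrix}\colon B\oplus C\to C'\oplus B'.
\]
If $\phi$ is an equivalence, then so is $|\mu|$, and $\phi^{-1}$ is the component $|B'|\to|B|$ of $|\mu|^{-1}$.
This is a fraction.

It remains to show that $\fib|\mu|$ is smoothable for every morphism $\mu$ of $\cB$.
After adding the identity of an object of $\cL$, we may assume that $\mu\colon\bigoplus_i X_i\to\bigoplus_l Y_l$ is a morphism of $\cL$.
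Write $\mu=\nu\pm g$, where $g\colon X_i\to Y_l$ is a single morphism of schemes.
Adjoin one or two copies of $X_i$ to both source and target.
Then $\nu-g$ and $\nu+g$ have the same fibers as
\begin{align*}
(x,x')&\mapsto(\nu x+gx',\ x_i+x'),\\
(x,x',x'')&\mapsto(\nu x+gx'',\ x_i+x',\ x'+x''),
\end{align*}
respectively.
By removing all terms of the original matrix in this way, we reach a matrix in which each entry is zero or a single morphism of schemes.
Each row of such a matrix is induced by a pointed morphism $\Spec(F)\sqcup\coprod_i X_i\to\Spec(F)\sqcup Y_l$.
Now apply Proposition \ref{prop:morphisms}.
\end{proof}

In particular, $|B|=\fib(|B|\to 0)$ is smoothable for every $B\in\cB$.
Hence finite sums of smoothable spectra are smoothable.

\begin{lemma}
\label{lem:pairs}
Let $V$ be a smooth affine scheme, and let $Z\subset V$ be the zero locus of a sequence of functions $h=(h_1,\dotsc,h_m)$.
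There is an object $\Theta(V,h)\in\cB$ with $|\Theta(V,h)|\simeq V/(V\minus Z)$ and with the following properties.
\begin{enumerate}[(1)]
\item If a longer sequence $(h,h')$ has zero locus $Z'$, the collapse map $V/(V\minus Z)\to V/(V\minus Z')$ is induced by a morphism $\Theta(V,h)\to\Theta(V,(h,h'))$.
\item For a morphism $g\colon V'\to V$ of smooth affine schemes, the map $V'/(V'\minus g^{-1}Z)\to V/(V\minus Z)$ is induced by a morphism $\Theta(V',hg)\to\Theta(V,h)$.
\item For a smooth affine scheme $W$ we have $\Theta(W\times V,h)=W\otimes\Theta(V,h)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The smooth morphism $t\colon Q_2\to\A^1$ has the two sections $\{u=0,z=0\}$ and $\{u=0,z=1\}$.
Pointed by the first one, $Q_2$ defines an object of $\SH(\A^1)$.
Its restriction to $\G$ is zero, since there $Q_2$ is an affine line.
The second section identifies its restriction along $i\colon\{0\}\to\A^1$ with $\unit$.
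By localization the object is $i_*\unit$, and the second section induces the unit $\unit\to i_*\unit$.

Consider the smooth affine $V$-scheme $V_h=V\times_{\A^m}Q_2^m$.
Let $e_l$ be its idempotent endomorphism that sets $u_l=z_l=0$.
Define $\Theta(V,h)$ to be the image of $\prod_l(1-e_l)$.
The object $V_h$ is the direct sum of the objects $\Theta(V,h_I)$ for all subsequences $h_I$ of $h$.
So $\Theta(V,h)$ lies in $\cB$ by induction on $m$.
By base change, the corresponding summand of $(V_h)_+$ in $\SH(V)$ is the smash product of the objects $V/\{h_l\neq 0\}$, which is $V/(V\minus Z)$.
The morphism in (1) is given by the second sections in the additional factors, followed by the projection to the summand.
Properties (2) and (3) follow from the construction.
\end{proof}

\begin{lemma}
\label{lem:loops}
Let $W$ be a smooth affine scheme, $m\geq 2$ and $j\geq 0$.
Identify $S^j$ with $(\A^1/\{0,1\})^{\wedge j}$.
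Every map $S^j\wedge W_+\to Q_{2m}$ in the pointed unstable motivic homotopy category is induced by a morphism $g\colon\A^j\times W\to Q_{2m}$ that sends each of the faces $z_l=0$ and $z_l=1$ to the origin.
\end{lemma}
\begin{proof}
We use three results from \cite[\S\S3.1, 3.3, 4.2]{ahw}.
First, $Q=Q_{2m}$ is the quotient $G/H$ of the split groups $G=SO_{2m+1}$ and $H=SO_{2m}$, and the torsor $G\to Q$ is Zariski locally trivial.
Second, Nisnevich locally trivial $H$-torsors on $\A^n\times W$ are extended from $W$.
Third, the simplicial set $\Sing Q(W)=Q(\Delta^\bullet\times W)$ is a model for the space of motivic maps from $W$ to $Q$.
The third result settles the case $j=0$.

By the first two results, a simplex of $\Sing Q(W)$ lifts to $G$ as soon as one of its vertices does.
The simplices that lift therefore form a union of components, which contains the base point.
This union is the quotient of the simplicial group $\Sing G(W)$ by the subgroup $\Sing H(W)$, and so it is a Kan complex.
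For $j\geq 1$ every element of $\pi_j\Sing Q(W)$ is thus represented by a morphism $\Delta^j\times W\to Q$ that is constant on all faces.
Compose it with the map $\A^j\to\Delta^j$ whose barycentric coordinates are
\[
1-z_1,\quad z_1(1-z_2),\quad\dotsc,\quad z_1\dotsm z_{j-1}(1-z_j),\quad z_1\dotsm z_j.
\]
This map sends faces into faces.
All faces are contractible, so the induced self-map of $S^j$ is the one defined by the same formula on the real cube and simplex.
The latter is a homeomorphism modulo the boundaries.
\end{proof}

The simplicial sphere in Lemma \ref{lem:loops} has no smooth model for $j>0$.
The next proof trades it for $\G^{\wedge j}$ in the target.

\begin{proposition}
\label{prop:spheretargets}
For $B\in\cB$ and $j,n\geq 0$, every map $|B|\to|\bG^j\otimes\bT^n|$ is geometric.
\end{proposition}
\begin{proof}
Let $g$ be as in Lemma \ref{lem:loops}, and put $Q=Q_{2m}$.
We first construct an equivalence $|\bT|\simeq\G\wedge S^1$, independent of $g$, under which
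\begin{equation}
\label{equation:suspendedloop}
\id\wedge g\colon\G^{\wedge j}\wedge S^j\wedge W_+\to\G^{\wedge j}\wedge Q
\end{equation}
becomes a fraction $|\bT^j\otimes W|\to|\bG^j\otimes\overline{Q}|$.

In $Q_2=\{tu=z(1-z)\}$ consider the open subscheme $U=\{t\neq 0\}\cong\G\times\A^1$, with coordinates $(t,z)$, and the lines $L_\epsilon=\{u=0,z=\epsilon\}$ for $\epsilon=0,1$.
Let $K$ be the subsheaf $U\cup L_0\cup L_1$.
The complement of $U$ consists of two disjoint affine lines, and $L_\epsilon$ meets the one with $z=\epsilon$ transversally in a single point.
By purity $K/U\to Q_2/U$ is an equivalence, so $K\to Q_2$ is a stable equivalence.
Moreover, $K$ is the unreduced suspension of $\G$, and the composite
\[
K\to K/(L_0\sqcup L_1)=(\G)_+\wedge(\A^1/\{0,1\})\to\G\wedge S^1
\]
is an equivalence.
This defines $|\bT|\simeq\G\wedge S^1$.

Write the equation of $Q\subset\A^{2m+1}$ as $q_1(x)+q_2(x)=0$, where $q_1$ is a nonzero linear form and $q_2$ is a quadratic form.
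Put
\[
\cQ=\{(t,x)\in\A^j\times\A^{2m+1}\mid q_1(x)+t_1\dotsm t_j\,q_2(x)=0\}.
\]
This scheme is smooth over $\A^j$ and has the zero section $x=0$.
Over the torus $\G^{\times j}$ it is identified with $\G^{\times j}\times Q$ by $x\mapsto t_1\dotsm t_jx$.
Over the complement of the torus it is a trivial vector bundle.
By localization in $\SH(\A^j)$, the open immersion induces a stable equivalence
\begin{equation}
\label{equation:dilatation}
(\G^{\times j})_+\wedge Q\xrightarrow{\simeq}\cQ/\A^j\simeq\widetilde{\cQ}.
\end{equation}
It is the realization of a morphism $\G^{\times j}\otimes\overline{Q}\to\overline{\cQ}$ of $\cB$.

Since $g$ vanishes on the faces, we have $g=\prod_l z_l(1-z_l)\cdot g'$ for a morphism $g'\colon\A^j\times W\to\A^{2m+1}$.
Let $(t_l,u_l,z_l)$ be the coordinates on the $l$th factor of $Q_2^j$, and define
\[
\widehat{g}\colon Q_2^j\times W\to\cQ,\qquad (t,u,z,w)\mapsto\bigl(t,\ u_1\dotsm u_j\,g'(z,w)\bigr).
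\]
On the dense open subscheme $U^j\times W$ this formula gives $\id\times g\colon\G^{\times j}\times\A^j\times W\to\G^{\times j}\times Q$.
In particular, $\widehat{g}$ does land in $\cQ$.
If one of the $j$ factors is restricted to $L_0$ or $L_1$, then $\widehat{g}$ lands in the zero section.
Therefore the map $(K^j\times W)_+\to\cQ/\A^j$ induced by $\widehat{g}$ is the composite
\[
(K^j\times W)_+\to(\G^{\times j})_+\wedge S^j\wedge W_+\xrightarrow{\id\wedge g}(\G^{\times j})_+\wedge Q\to\cQ/\A^j.
\]
Hence \eqref{equation:suspendedloop} is obtained by restricting $\widehat{g}$ to the summand $\bT^j\otimes W$, applying the inverse of \eqref{equation:dilatation}, and projecting to the summand $\bG^j\otimes\overline{Q}$.
This is a fraction.

To prove the proposition we may assume that $B=W$ is a smooth affine scheme.
Let $\phi\colon W_+\to|\bG^j\otimes\bT^n|$ be given.
Since $\G$ is invertible, $\id_{|\bT^j|}\wedge\phi$ is, up to a permutation of factors, the smash product of $\id_{|\bG^j|}$ with a stable map $\psi\colon S^j\wedge W_+\to Q_2^{\wedge(n+j)}$.
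By \cite[Theorem 5.2]{voevodsky}, for large $a$ and $m=n+j+a$ the map $\psi\wedge\id_{|\bT^a|}$ is the stabilization of an unstable map
\[
S^j\wedge W_+\wedge Q_2^{\wedge a}\to Q_2^{\wedge m}.
\]
Precompose it with the projection from $S^j\wedge(W\times Q_2^a)_+$, and compose it with a pointed unstable equivalence $\kappa\colon Q_2^{\wedge m}\to Q_{2m}$.
Lemma \ref{lem:loops} and the first part of the proof apply to the result, with $W\times Q_2^a$ in place of $W$.
On restricting to the summand $\bT^a$ of $Q_2^a$, we find that $(\id\wedge\kappa)\circ(\phi\wedge\id_{|\bT^{j+a}|})$ is a fraction, up to permutations of factors.
These permutations are morphisms of $\cB$.

Finally, the composite $Q_2^m\to Q_2^{\wedge m}\to Q_{2m}$ is represented by a morphism of schemes, by Lemma \ref{lem:loops} for $j=0$.
So $\kappa$ is induced stably by a morphism $\bT^m\to\overline{Q_{2m}}$ of $\cB$.
By Proposition \ref{prop:geometric} the map $\phi$ is geometric.
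\end{proof}

Call a smooth projective variety \emph{special} if it admits a closed immersion into $(\PP^1)^N$ for some $N$.
The advantage of this ambient variety over $\PP^N$ is that its dual is a sum of spheres.

\begin{proposition}
\label{prop:celltargets}
Let $\sX$ be smoothable, let $P$ be special, and let $p\leq 2q$.
Then the fiber of every map $\phi\colon\sX\to\Sigma^{p,q}P^\vee$ is smoothable.
\end{proposition}
\begin{proof}
Let $P\subset R=(\PP^1)^N$.
Choose an affine bundle $J\colon R'\to R$ with $R'$ affine, for example $R'=Q_2^N$, and put $P'=J^{-1}(P)$.
Choose a vector bundle $V$ on $R'$ with $V\oplus J^*\cT_R\cong\cO^a$.
We also write $V$ for its total space and $o\colon R'\to V$ for the zero section.
For $\sG\in\SH(R)$, purity, homotopy invariance and duality give equivalences
\[
V_\sharp\, o_*J^*\sG\simeq R'_\sharp\Sigma^{V}J^*\sG\simeq T^a\wedge R_\sharp\Sigma^{-\cT_R}\sG\simeq T^a\wedge R_*\sG.
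\]
They are natural in $\sG$ and commute with smashing with objects of $\SH$.
Apply them to direct images from $P$.
With $\iota\colon P'\to V$ the inclusion, this yields
\begin{equation}
\label{equation:duality}
V_\sharp\,\iota_*J^*\sG\simeq T^a\wedge P_*\sG\qquad\text{for }\sG\in\SH(P).
\end{equation}
In particular, the restriction map $T^a\wedge R^\vee\to T^a\wedge P^\vee$ is the collapse map $V/(V\minus R')\to V/(V\minus P')$.
By Lemma \ref{lem:pairs}(1) it is induced by a morphism $\Theta_R\to\Theta_P$ of $\cB$.

The spectrum $|\Theta_R|\simeq T^a\wedge(\unit\oplus T^{-1})^{\wedge N}$ is a finite sum of nonnegative powers of $T$, since $a\geq N$.
Choose an equivalence $\epsilon$ from $|\Theta_R|$ to a sum of spectra $|\bT^n|$.
By Proposition \ref{prop:spheretargets}, both $\epsilon$ and its composite with the unit $T^a\to T^a\wedge R^\vee$ are geometric.
Hence the unit $|\bT^a|\to|\Theta_R|$ is geometric, and so is the unit
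\[
\upsilon\colon|\bT^a|\to|\Theta_P|\simeq T^a\wedge P^\vee.
\]

After smashing with a large power of $T$, we may assume that $\phi=\phi_0\wedge\id_{T^a}$ for a map
\[
\phi_0\colon|B|\to|S|\wedge P^\vee\simeq P_*P^*|S|,
\]
where $B\in\cB$ and $S=\bG^{2q-p}\otimes\bT^n$ with $n\geq 0$.
Let $\psi\colon P^*|B|\to P^*|S|$ be adjoint to $\phi_0$.
Then $\phi$ is the composite
\[
|B\otimes\bT^a|\xrightarrow{\id\wedge\upsilon}|B\otimes\Theta_P|\xrightarrow{T^a\wedge P_*\psi}|S\otimes\Theta_P|.
\]
By Proposition \ref{prop:geometric} it suffices to show that the second map is geometric.

Since $P'$ is smooth and affine, there is an affine \'etale neighborhood $V'\to V$ of $P'$, an isomorphism over $P'$, with a retraction $r\colon V'\to P'$ \cite[Tag 07M7]{stacks}.
Lemma \ref{lem:pairs}(2) gives a morphism $\Theta'\to\Theta_P$ of $\cB$ realizing the excision equivalence $V'/(V'\minus P')\to V/(V\minus P')$.
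Thus we may replace $V$ by $V'$ in \eqref{equation:duality}, and $\Theta_P$ by $\Theta'$.
In $\SH(V')$ we have
\[
\iota_*J^*\psi\simeq\iota_*\iota^*r^*J^*\psi\simeq(r^*J^*\psi)\wedge\iota_*\unit.
\]
Applying $V'_\sharp$ identifies $T^a\wedge P_*\psi$ with the composite
\[
|B\otimes\Theta'|\xrightarrow{\id\wedge\delta}|B\otimes P'\otimes\Theta'|\xrightarrow{\psi'\wedge\id}|S\otimes\Theta'|.
\]
Here $\delta$ is induced by $(r,\id)\colon V'\to P'\times V'$, and $\psi'\colon|B|\wedge P'_+\to|S|$ is adjoint to $J^*\psi$.
The map $\delta$ comes from $\cB$ by Lemma \ref{lem:pairs}(2) and (3), and $\psi'$ is geometric by Proposition \ref{prop:spheretargets}.
\end{proof}

\section{The smoothing theorem}
\label{sec:smoothing}
By a \emph{block} we mean a spectrum $\Sigma^{p,q}P^\vee$ with $P$ special and $p\leq 2q$.
Let $\cC\subset\SH$ be the smallest class that contains $0$ and all blocks and is closed under equivalences and extensions.
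It is closed under $\Sigma^{p,q}$ for $p\leq 2q$.
In particular it is closed under $\Sigma^{-1,0}$, and hence under fibers.

\begin{lemma}
\label{lem:special}
Every variety is birational to a special one.
\end{lemma}
\begin{proof}
By resolution of singularities we may start with a smooth projective variety $P$, say of dimension $d$.
Choose general sections $a_l,b_l$ of a very ample line bundle, where $1\leq l\leq N$ and $N>2d$.
Let $P'\subset P\times(\PP^1)^N$ be defined by the equations $\lambda_la_l+\mu_lb_l=0$, where $(\lambda_l:\mu_l)$ are the coordinates on the $l$th projective line.
By Bertini's theorem $P'$ is smooth of pure dimension $d$.
The locus in $P$ where exactly $e$ of the pencils have a base point is empty or of codimension $2e$, and the fibers of $P'\to P$ over it have dimension $e$.
For $e=0$ the projection is an isomorphism over this locus.
Hence $P'$ is integral and birational to $P$.

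Consider a subscheme of length two of $P_{\overline{F}}$.
By very ampleness, it is a condition of codimension one on $(a_l,b_l)$ that some member of the $l$th pencil contains it.
These subschemes form a family of dimension at most $2d<N$, so none of them lies in a member of every pencil.
The geometric fibers of the proper morphism $P'\to(\PP^1)^N$ thus have length at most one, and it is a closed immersion.
\end{proof}

\begin{lemma}
\label{lem:blocks}
For every smooth scheme $Y$ the spectrum $Y_+$ lies in $\cC$.
\end{lemma}
\begin{proof}
Since $Y_+\simeq Y_!\Sigma^{\cT_Y}\unit$, it suffices to prove that $Z_!\Sigma^\xi\unit\in\cC$ for every reduced scheme $Z$ and every vector bundle $\xi$ on $Z$.
We use induction on the dimension.
For a dense open subscheme $U\subset Z$ with reduced complement $Z'$ there is a cofiber sequence
\[
U_!\Sigma^\xi\unit\to Z_!\Sigma^\xi\unit\to Z'_!\Sigma^\xi\unit,
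\]
whose last term lies in $\cC$.
So the assertions for $Z$ and for $U$ are equivalent.
We may therefore assume first that $Z$ is a variety and $\xi$ is trivial, and then by Lemma \ref{lem:special} that $Z$ is special.
In this case $Z_!\Sigma^\xi\unit$ is a block.
\end{proof}

Two properties of algebraic cobordism are needed.
First, $\MGL$ is the colimit of the Thom spectra $\sC_n$ of the virtual bundles $\gamma_n-n$, where $\gamma_n$ is the tautological bundle on the Grassmannian of $n$-planes in $\A^{2n}$.
The unit $\unit\to\sC_n$ is given by the inclusion of an open Schubert cell.
By purity, the remaining Schubert cells exhibit the cofiber $\sC_n/\unit$ as an iterated extension of spheres $T^i$.
The second property is the following standard vanishing result.

\begin{lemma}
\label{lem:mgl}
If $\sK$ is compact and $H^{p,q}(\sK;\Z)=0$ for all $p>2q$, then $\MGL^{p,q}(\sK)=0$ for all $p>2q$.
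\end{lemma}
\begin{proof}
By \cite[\S8]{hoyois.mgl} and \cite{spitzweck}, the $n$th slice of $\MGL$ is a finite sum of copies of $\Sigma^{2n,n}\MZ$, and the $n$th effective cover $\mathsf{f}_n\MGL$ is $n$-connective in the homotopy $t$-structure.
For $p>2q$ it follows that every map $\sK\to\Sigma^{p,q}\MGL$ lifts to $\Sigma^{p,q}\mathsf{f}_n\MGL$ for all $n$.
For large $n$ such a lift is zero, because $\sK$ is compact and smooth schemes have finite Nisnevich cohomological dimension.
\end{proof}

\begin{theorem}
\label{thm:main}
Over a field of characteristic zero, the following conditions on a motivic spectrum $\E$ are equivalent.
\begin{enumerate}[(1)]
\item For some, equivalently all large, integers $a\geq 0$, the spectrum $\Sigma^{2a,a}\E$ is the suspension spectrum of a pointed smooth affine variety.
\item The spectrum $\E$ is a finite iterated extension of spectra $\Sigma^{p,q}Y_+$ with $Y$ smooth and $p\leq 2q$.
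\item The spectrum $\E$ is finite, and $H^{p,q}(\E\wedge P_+;\Z)=0$ for every smooth projective variety $P$ and all $p>2q$.
\end{enumerate}
\end{theorem}
\begin{proof}
Condition (1) implies (2) because $\widetilde{X}$ is an extension of $X_+$ by $S^{-1,0}$.
Condition (2) implies (3) because the motivic cohomology of a smooth scheme vanishes for $p>2q$.

\emph{(2) implies (1).}
By Lemma \ref{lem:blocks} we have to show that every object of $\cC$ is smoothable.
Note first that
\begin{equation}
\label{equation:fibers}
\text{$\fib(\sX\to\sZ)$ is smoothable whenever $\sX$ is smoothable and $\sZ\in\cC$.}
\end{equation}
For a block $\sZ$ this is Proposition \ref{prop:celltargets}.
If $\sZ$ is an extension of $\sZ''$ by $\sZ'$, then $\fib(\sX\to\sZ)$ is the fiber of a map $\fib(\sX\to\sZ'')\to\sZ'$.
So \eqref{equation:fibers} follows by induction.

By induction on the number of blocks, it suffices to consider a cofiber sequence $\sZ\to\E\to\sX$ in which $\sX$ is smoothable and $\sZ=\Sigma^{p,q}P^\vee$ is a block.
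If $p<2q$, then $\Sigma^{1,0}\sZ$ is again a block, and $\E=\fib(\sX\to\Sigma^{1,0}\sZ)$ is smoothable.

Suppose that $p=2q$.
The composite $\sX\to\Sigma^{1,0}\sZ\to\Sigma^{1,0}\MGL\wedge\sZ$ is an element of $\MGL^{2q+1,q}(\sX\wedge P_+)$, which is zero by Lemma \ref{lem:mgl}.
Since $\sX$ is compact, the composite with $\sC_n$ in place of $\MGL$ is zero for some $n$.
Hence the map $\sZ\to\sC_n\wedge\sZ$ extends over $\E$.
The pushout of $\E\leftarrow\sZ\to\sC_n\wedge\sZ$ is then $\sX\oplus(\sC_n\wedge\sZ)$, and we obtain a cofiber sequence
\begin{equation}
\label{equation:effacement}
\E\to\sX\oplus(\sC_n\wedge\sZ)\to(\sC_n/\unit)\wedge\sZ.
\end{equation}
Its last term lies in $\cC$.
The spectrum $\sC_n\wedge\sZ$ is the Thom spectrum of a virtual vector bundle on a smooth projective variety.
By Jouanolou's trick it is, up to a power of $T$, the Thom space of a vector bundle on a smooth affine scheme.
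It is therefore smoothable by Lemma \ref{lem:pairs} and Proposition \ref{prop:geometric}.
So the middle term of \eqref{equation:effacement} is smoothable, and \eqref{equation:fibers} shows that $\E$ is smoothable.

\emph{(3) implies (1).}
From the equivalence of (1) and (2) we know that smoothable spectra are closed under extensions, fibers, and $\Sigma^{p,q}$ for $p\leq 2q$.
Let $\cI$ be the class of spectra $\sG$ such that every map from a compact spectrum to $\sG$ factors through a smoothable one.
It is closed under retracts, filtered colimits, and $\Sigma^{p,q}$ for $p\leq 2q$.

The class $\cI$ is also closed under extensions.
Indeed, let $\sG'\to\sG\to\sG''$ be a cofiber sequence with outer terms in $\cI$, and let $\sK\to\sG$ be a map with $\sK$ compact.
Factor $\sK\to\sG''$ through a smoothable $\sX''$, and let $\sK'$ be the fiber of $\sK\to\sX''$.
The induced map $\sK'\to\sG'$ factors through a smoothable $\sX'$.
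Then $\sK\to\sG$ factors through the pushout of $\sK\leftarrow\sK'\to\sX'$, which is an extension of $\sX''$ by $\sX'$.

Now let $\E$ satisfy (3).
We claim that $\MGL\wedge\E\in\cI$.
Consider the $\MGL$-modules $\MGL\wedge T^q\wedge P_+$ with $P$ a smooth projective variety and $q\in\Z$.
By duality and the Thom isomorphism, they are also the modules of the form $\MGL\wedge T^{q}\wedge P^\vee$.
By Lemma \ref{lem:mgl} there are no nonzero module maps from one of them to a positive simplicial suspension of another.
In this situation \cite[Theorem 4.3.2, Proposition 5.2.2]{bondarko} provides a bounded weight structure on the thick subcategory they generate, whose heart consists of the retracts of their finite sums.
Consequently, if an object of this subcategory has no nonzero maps to positive simplicial suspensions of the generators, then it is an iterated extension of nonpositive simplicial suspensions of objects of the heart.
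The module $\MGL\wedge\E$ lies in the subcategory by Lemma \ref{lem:blocks}, and it satisfies the hypothesis by (3) and Lemma \ref{lem:mgl}.
For $p\leq 2q$ the spectrum $\Sigma^{p,q}\MGL\wedge P_+$ is the colimit of the smoothable spectra $\Sigma^{p,q}\sC_n\wedge P_+$, so it lies in $\cI$.
The claim follows.

Let $\sI$ be the fiber of $\unit\to\MGL$.
It is a filtered colimit of iterated extensions of spheres $S^{2i-1,i}$.
Therefore $\sI^{\wedge s}\wedge\MGL\wedge\E\in\cI$ for all $s\geq 0$.
Since $\E$ is finite, there is a $d\geq 0$ such that $\Sigma^{-d,0}\E$ satisfies (2).
It follows that $\sI^{\wedge d}\wedge\E\in\cI$.
The cofiber sequences
\[
\sI^{\wedge(s+1)}\wedge\E\to\sI^{\wedge s}\wedge\E\to\sI^{\wedge s}\wedge\MGL\wedge\E
\]
show by descending induction that $\E\in\cI$.
As $\E$ is compact, it is a retract of a smoothable spectrum $\sX$.

It remains to remove the retract.
If $e$ is the corresponding idempotent of $\sX$, then $\fib(1-e)\simeq\E\oplus\Sigma^{-1,0}\E$ is smoothable.
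The map
\[
\E\oplus\Sigma^{-n,0}\E\to\Sigma^{-n,0}\E\oplus\Sigma^{-n-1,0}\E
\]
whose only nonzero component is the identity of $\Sigma^{-n,0}\E$ has fiber $\E\oplus\Sigma^{-n-2,0}\E$.
By induction $\E\oplus\Sigma^{-n,0}\E$ is smoothable for every odd $n\geq 1$.
For $n\geq d$ the summand $\Sigma^{-n,0}\E$ is smoothable, and $\E$ is the fiber of the projection onto it.
\end{proof}

\begin{corollary}
\label{cor:finite}
Over a field of characteristic zero, every finite motivic spectrum is equivalent to $\Sigma^{-p,-q}\widetilde{X}$ for a pointed smooth affine variety $X$ and integers $p\geq q\geq 0$.
For every finite cell spectrum whose cells $S^{i,j}$ satisfy $i\leq 2j$, one may take $p=2q$.
\end{corollary}
\begin{proof}
If $\E$ is finite, then $\Sigma^{d,d}\E$ satisfies Theorem \ref{thm:main}(2) for large $d$.
For the cell spectra in question one may take $d=0$.
\end{proof}

\begin{remark}
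\label{rem:kq}
The spectra $\MGL$, $\KGL$ and $\KQ$ are sequential colimits of smoothable spectra, by their descriptions in terms of Grassmannians \cite{voevodsky}, \cite{pw}.
The very effective cover $\kq$ has no description of this kind, and neither does any of its bigraded suspensions.
Indeed, by the Milnor sequence the mod-$2$ motivic cohomology of such a colimit vanishes for $p>2q+1$.
But $H^{\star}(\kq;\Z/2)$ is the quotient $\cA^\star/\!/\cA^\star(1)$ of the motivic Steenrod algebra \cite{aro}.
In this quotient the product of Milnor operations $\mathsf{Q}_2\dotsm\mathsf{Q}_n$ is nonzero, and its bidegree satisfies $p-2q=n-1$.
\end{remark}

\section{$K$-theory computations}
\label{sec:computations}
In this section $F=\CC$.
We apply Theorem \ref{thm:main} to a finite form of the cofiber of $\tau$.
The self-map in the next lemma is well known; see \cite{beo} for a general discussion.

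\begin{lemma}
\label{lem:tau}
For every integer $m\geq 2$ there is a map $\tau\colon\Sigma^{0,-1}\unit/m\to\unit/m$ whose Betti realization is an equivalence.
Its component $S^{0,-1}\to S^{1,0}$ from the bottom cell to the top cell is the symbol $[\zeta]$ of a primitive $m$th root of unity.
\end{lemma}
\begin{proof}
By \cite{morel} we have $\pi_{-1,-1}\unit\cong K^{MW}_1(\CC)\cong\CC^\times$.
The element $[\zeta]$ has order $m$, so it lifts along the boundary map $\partial\colon\unit/m\to S^{1,0}$ to a map $\tau_0\colon S^{0,-1}\to\unit/m$.
As in topology, multiplication by $m$ on $\unit/m$ is either zero or factors through $\eta_{\mathrm{top}}\circ\partial$.
The product $\eta_{\mathrm{top}}[\zeta]$ vanishes, because $[\zeta]$ is divisible by $2$.
Hence $m\tau_0=0$, and $\tau_0$ extends to a map $\tau$.

The Hurewicz image of $\tau_0$ in $H^{0,1}(\CC;\Z/m)\cong\mu_m(\CC)$ has Bockstein $\zeta$, so it is a generator.
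Betti realization maps this group isomorphically to $\Z/m$.
Thus the realization of $\tau$ is a self-map of the topological Moore spectrum that induces an isomorphism on integral homology.
\end{proof}

\begin{theorem}
\label{thm:serre}
For every finite abelian group $A$ there is a smooth complex affine variety $X$ such that the manifold $X(\CC)$ is contractible and
\[
K_0(X)\cong\Z\oplus A,\qquad CH^{*}(X)\cong\Z\oplus A,\qquad W^i(X)\cong W^i(\CC)\oplus A/2\quad(i\in\Z/4).
\]
Moreover, $K_n(X)\cong K_n(\CC)$ for $n>0$.
If $A\neq 0$, then $X$ carries an algebraic vector bundle that is not stably trivial, and no suspension $\Sigma^{p,q}X$ is $\A^1$-contractible.
\end{theorem}
\begin{proof}
Define $\E_m$ by the cofiber sequence
\begin{equation}
\label{equation:ctau}
\Sigma^{-4,-1}\unit/m\xrightarrow{\tau}\Sigma^{-4,0}\unit/m\to\E_m.
\end{equation}
Its cells have bidegrees $(-4,0)$, $(-3,0)$, $(-3,-1)$ and $(-2,-1)$, all in the range $p\leq 2q$.
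Write $A=\bigoplus_l\Z/m_l$.
By Theorem \ref{thm:main} there is a pointed smooth affine variety $X$ with
\[
\widetilde{X}\simeq T^a\wedge\bigoplus_l\E_{m_l}.
\]
By Lemmas \ref{lem:deformation} and \ref{lem:intersection} we may replace $X$ by a smooth affine model of $T\wedge X$, so that $X(\CC)$ is simply connected.
By Lemma \ref{lem:tau} the reduced homology of $X(\CC)$ vanishes.
Hence $X(\CC)$ is contractible.
It remains to compute the cohomology of $\E_m$ with respect to $\KGL$, $\MZ$ and $\KW$.
The factor $T^a$ does not affect the groups in the statement, apart from a shift of degrees.

By Bott periodicity, mapping \eqref{equation:ctau} to $\KGL$ gives an exact sequence
\[
\dotsm\to[\Sigma^{n,0}\E_m,\KGL]\to K_{n-3}(\CC;\Z/m)\xrightarrow{\tau^*}K_{n-1}(\CC;\Z/m)\to[\Sigma^{n-1,0}\E_m,\KGL]\to\dotsm.
\]
The group $K_j(\CC;\Z/m)$ is zero for $j<0$.
For $j\geq 0$, Suslin's theorem \cite{suslin} says that Betti realization maps it isomorphically to $\pi_j(\mathrm{KU}/m)$, which is $\Z/m$ for even $j$ and zero for odd $j$.
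Since $\tau$ realizes to an equivalence, $\tau^*$ is an isomorphism for $n\geq 3$.
For $n\leq 2$ its source is zero, and its target is nonzero only for $n=1$.
Therefore $[\E_m,\KGL]\cong\Z/m$, and $[\Sigma^{n,0}\E_m,\KGL]=0$ for $n\neq 0$.
This determines $K_*(X)$.

Similarly, the map induced by $\tau$ on $H^{p,q}(-;\Z)$ has the form
\[
H^{p+3,q}(\CC;\Z/m)\to H^{p+3,q+1}(\CC;\Z/m).
\]
The group $H^{i,j}(\CC;\Z/m)$ is zero for $j<0$, and for $j\geq 0$ it maps isomorphically to the singular cohomology of a point.
So the displayed map is an isomorphism unless $(p,q)=(-3,-1)$, where it is $0\to\Z/m$.
Thus the motivic cohomology of $\E_m$ is a single group $\Z/m$ in bidegree $(-2,-1)$.
This bidegree satisfies $p=2q$, and the formula for $CH^*(X)$ follows.

Finally, $\KW^{p,q}(X)=W^{p-q}(X)$ by \cite{hornbostel}, and $W^i(\CC)$ is $\Z/2$ for $i\equiv 0\bmod 4$ and zero otherwise.
We grade by $p-q$ modulo $4$.
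For odd $m$ the Witt groups of all terms of \eqref{equation:ctau} vanish.
For even $m$ the middle term has $\Z/2$ in degrees $0$ and $1$, and the first term has $\Z/2$ in degrees $1$ and $2$.
In degree $1$ the map $\tau^*$ is multiplication by $[\zeta]$.
This is zero, since $\eta$ acts invertibly on $\KW$ and $\eta[\zeta]=\langle\zeta\rangle-1=0$ over $\CC$.
Hence $\E_m$ has a single $\Z/2$ in each of the four degrees.
This gives $W^i(X)$.

If $A\neq 0$, then $K_0(X)\neq\Z$, which implies the last two assertions.
\end{proof}

\begin{remark}
The desuspension in \eqref{equation:ctau} puts the top cell exactly on the line $p=2q$.
One more simplicial desuspension would move the group $A$ from $K_0(X)$ to $K_1(X)$.
So the application to vector bundles uses the full range of Theorem \ref{thm:main}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{aro}
A.~Ananyevskiy, O.~R\"ondigs, and P.~A. {\O}stv{\ae}r.
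On very effective hermitian $K$-theory.
\emph{Math. Z.} 294, 2020.

\bibitem{asok}
A.~Asok.
Motives of some acyclic varieties.
\emph{Homology Homotopy Appl.} 13, 2011.

\bibitem{ad}
A.~Asok and B.~Doran.
Vector bundles on contractible smooth schemes.
\emph{Duke Math. J.} 143, 2008.

\bibitem{adf}
A.~Asok, B.~Doran, and J.~Fasel.
Smooth models of motivic spheres and the clutching construction.
\emph{Int. Math. Res. Not.}, 2017.

\bibitem{ado}
A.~Asok, A.~Dubouloz, and P.~A. {\O}stv{\ae}r.
Geometric models for algebraic suspensions.
\emph{Int. Math. Res. Not.}, 2023.

\bibitem{ahw}
A.~Asok, M.~Hoyois, and M.~Wendt.
Affine representability results in $\A^1$-homotopy theory II: principal bundles and homogeneous spaces.
\emph{Geom. Topol.} 22, 2018.

\bibitem{ao}
A.~Asok and P.~A. {\O}stv{\ae}r.
$\A^1$-homotopy theory and contractible varieties: a survey.
In \emph{Lecture Notes in Math.} 2292. Springer, 2021.

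\bibitem{ayoub}
J.~Ayoub.
Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique.
\emph{Ast\'erisque} 314--315, 2007.

\bibitem{beo}
T.~Bachmann, E.~Elmanto, and P.~A. {\O}stv{\ae}r.
On \'etale motivic spectra and Voevodsky's convergence conjecture.
arXiv:2003.04006.

\bibitem{bondarko}
M.~V. Bondarko.
Weight structures vs.\ $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general).
\emph{J. K-Theory} 6, 2010.

\bibitem{cohn}
P.~M. Cohn.
\emph{Free rings and their relations}.
Second edition. Academic Press, 1985.

\bibitem{dpo}
A.~Dubouloz, S.~Pauli, and P.~A. {\O}stv{\ae}r.
$\A^1$-contractibility of affine modifications.
\emph{Internat. J. Math.} 30, 2019.

\bibitem{hornbostel}
J.~Hornbostel.
$\A^1$-representability of hermitian $K$-theory and Witt groups.
\emph{Topology} 44, 2005.

\bibitem{hoyois.mgl}
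M.~Hoyois.
From algebraic cobordism to motivic cohomology.
\emph{J. Reine Angew. Math.} 702, 2015.

\bibitem{hoyois.six}
M.~Hoyois.
The six operations in equivariant motivic homotopy theory.
\emph{Adv. Math.} 305, 2017.

\bibitem{hko}
M.~Hoyois, A.~Krishna, and P.~A. {\O}stv{\ae}r.
$\A^1$-contractibility of Koras-Russell threefolds.
\emph{Algebr. Geom.} 3, 2016.

\bibitem{kz}
S.~Kaliman and M.~Zaidenberg.
Affine modifications and affine hypersurfaces with a very transitive automorphism group.
\emph{Transform. Groups} 4, 1999.

\bibitem{morel}
F.~Morel.
\emph{$\A^1$-algebraic topology over a field}.
Lecture Notes in Math. 2052. Springer, 2012.

\bibitem{mv}
F.~Morel and V.~Voevodsky.
$\A^1$-homotopy theory of schemes.
\emph{Publ. Math. IH\'ES} 90, 1999.

\bibitem{pw}
I.~Panin and C.~Walter.
On the motivic commutative ring spectrum $\mathbf{BO}$.
\emph{St. Petersburg Math. J.} 30, 2019.

\bibitem{spitzweck}
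M.~Spitzweck.
Relations between slices and quotients of the algebraic cobordism spectrum.
\emph{Homology Homotopy Appl.} 12, 2010.

\bibitem{so}
M.~Spitzweck and P.~A. {\O}stv{\ae}r.
Motivic twisted $K$-theory.
\emph{Algebr. Geom. Topol.} 12, 2012.

\bibitem{stacks}
The Stacks project authors.
\emph{The Stacks project}.

\bibitem{suslin}
A.~A. Suslin.
On the $K$-theory of local fields.
\emph{J. Pure Appl. Algebra} 34, 1984.

\bibitem{voevodsky}
V.~Voevodsky.
$\A^1$-homotopy theory.
\emph{Doc. Math.}, Extra Volume ICM I, 1998.

\end{thebibliography}

\end{document}
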